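\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Alfv\'en wave turbulence]{Derivation of the kinetic equation of Alfv\'en wave turbulence from ideal MHD with a fluctuating mean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
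We consider the 3D ideal MHD equations on a large torus, in a uniform magnetic field with a white-in-time fluctuation of strength $\kappa$. We prove that, with probability tending to one, weakly nonlinear solutions stay smooth up to any fixed multiple of the kinetic time. Their energy spectrum converges in probability to the solution of a wave kinetic equation with broadened resonances. If $\kappa$ tends to zero sufficiently slowly, the limit solves the kinetic equation of Galtier, Nazarenko, Newell and Pouquet, on every interval on which that equation has a regular solution. We use no viscosity, resistivity or frequency cut-off.
\end{abstract}

\subjclass[2020]{76W05, 76F55, 60H15, 35Q35}
\keywords{Wave turbulence, ideal MHD, transport noise, kinetic limit}
\maketitle

\section{Introduction}

\textbf{Model and motivation.}
An ideal incompressible plasma in a uniform magnetic field carries two families of Alfv\'en waves, described by the Els\"asser fields $z^+$ and $z^-$. On the torus $(\R/2\pi L\mathbb Z)^3$ we consider, for $\sigma=\pm$,
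\begin{equation}\label{eq:mhd}
\begin{gathered}
\mathrm dz^\sigma+\big(\eps(z^{-\sigma}\cdot\nabla)z^\sigma+\nabla\pi\big)\dd t=\frac\sigma2\sum_{j=1}^3\partial_jz^\sigma\circ\mathrm dB_j,\qquad \operatorname{div}z^\sigma=0,\\
B(t)=te_1+\sqrt{2\kappa}\,W(t).
\end{gathered}
\end{equation}
Here $\eps$ is the amplitude of the waves, $W$ is a three-dimensional Wiener process and $\frac12\dot B$ is the uniform field. For $\kappa=0$ these are the ideal MHD equations. For $\kappa>0$ the field fluctuates, as a simple model of the random large-scale field in Kraichnan's picture \cite{Kr}.

Weak turbulence theory predicts that, for large $L$ and small $\eps$, the spectral tensors $n^\sigma(t,k)\in\mathbb C^{3\times3}$ evolve on the \emph{kinetic} time scale $\eps^{-2}$ according to
\begin{equation}\label{eq:wke}
\partial_tn^\sigma=\cK^\sigma_\kappa[n^{-\sigma}]n^\sigma,\qquad \cK^\sigma_\kappa[m]u=G[m]u-\Gamma[m]u-u\Gamma[m]^*.
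\end{equation}
With $P_k$ the orthogonal projection onto $k^\perp$ and $\Pi=P_kP_{k-p}P_k$, the gain and loss terms are given by
\begin{align*}
G[m]u(k)&=2\int_{\R^3}r_\kappa(p)\,(k\cdot m(p)k)\,P_kP_{k-p}\,u(k-p)\,P_{k-p}P_k\dd p,\\
\Gamma[m](k)&=\int_{\R^3}\nu^\sigma_\kappa(p)\,(k\cdot m(p)k)\,\Pi\dd p,
\end{align*}
where $r_\kappa=\operatorname{Re}\nu_\kappa^\sigma$ and
\[
\nu^\sigma_\kappa(p)=\frac1{\kappa|p|^2+i\sigma p_1}\quad(\kappa>0),\qquad
\nu_0^\sigma(p)=\pi\delta(p_1)-i\sigma\,\mathrm{p.v.}\frac1{p_1}.
\]
For $\kappa=0$ this is the matrix form of the closure of Galtier, Nazarenko, Newell and Pouquet \cite{GNNP}, who write it as eight scalar equations. Their derivation is formal. A proof has to deal with two difficulties.
\begin{itemize}
\item The energy transfer is mediated by modes with $p_1=0$, which do not oscillate. For this reason the validity of the closure has long been debated \cite{Na,Sch}.
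\item The system is quasilinear and has no dissipation, so the solution might not exist up to the kinetic time. The global results of \cite{BSS,HXY} need localised waves that eventually separate, and do not apply to homogeneous turbulence.
\end{itemize}

\textbf{Rigorous wave turbulence.}
For the cubic Schr\"odinger equation the kinetic equation was derived by Deng and Hani \cite{DH1}, following \cite{BGHS}, and then on the whole lifespan of its solution \cite{DH2}. Forced and damped versions are treated in \cite{DK,GH}. Energy-preserving noise that randomises the phases was used by Faou \cite{Fa}, who obtains a linearised three-wave equation. It was also used by Staffilani and Tran \cite{ST}, who derive a nonlinear one with resonance broadening from a lattice Zakharov--Kuznetsov equation. That work is the closest to ours.

Much less is known for quasilinear systems. For two-dimensional gravity water waves, Deng, Ionescu and Pusateri \cite{DIP} construct random solutions on a long but sub-kinetic time scale; see also \cite{Lu} for the quasilinear MMT model. We are not aware of a published derivation of \eqref{eq:wke} from the MHD equations, with or without noise.

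\textbf{Main results.}
For fixed $\kappa>0$ and $\eps\le L^{-20}$ we show that the solution of \eqref{eq:mhd} exists up to time $T\eps^{-2}$ with probability tending to one, for every $T$. Its empirical spectrum converges in probability to the solution of \eqref{eq:wke}; see Theorem \ref{thm:1}. Theorem \ref{thm:2} removes the broadening: if $\kappa\to0$ slowly enough, the limit is the equation of \cite{GNNP}, for as long as it has a regular solution. The noise is essential, and we make no claim about \eqref{eq:mhd} with $\kappa=0$.

The noise acts by translations and therefore drops out of the estimates in every Sobolev norm. This property of transport noise with constant coefficients was exploited for the Navier--Stokes equations in \cite{BMPW}. In \eqref{eq:mhd} the two families are translated in opposite directions, so the noise also averages the nonlinearity. We capture this by perturbed test functions \cite{PSV}; for stochastic averaging in wave turbulence compare \cite{KM}. No diagrammatic expansion is needed. The corrected $H^5$-norm loses no derivatives, as in the modified energy method of \cite{HITW}. Two quartic functionals exclude concentration in Fourier space and in physical space, and this makes the limit deterministic.

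\section{Mathematical framework}

\subsection{Function spaces}
Let $L\in\mathbb N$ and $\Lambda=L^{-1}\mathbb Z^3\setminus\{0\}$. All fields $z^\sigma$ are real, solenoidal and of mean zero:
\[
z^\sigma=\sum_{k\in\Lambda}a_k^\sigma e^{ik\cdot x},\qquad a^\sigma_{-k}=\overline{a^\sigma_k},\qquad k\cdot a_k^\sigma=0,\qquad a_0^\sigma:=0.
\]
The dot product is bilinear. Integrals over the torus use the normalised measure, $\la k\ra^2=1+|k|^2$ and $\|z^\sigma\|_{H^s}^2=\sum\la k\ra^{2s}|a_k^\sigma|^2$. We write $P$ for the Leray projection, $P^\perp=I-P$ and $\omega(k)=1+|k|^{-2}$. Constants never depend on $L$ or $\eps$.

A \emph{spectrum} is a measurable function $m$ on $\R^3$, with values in the non-negative Hermitian matrices, such that $m(k)k=0$ and $m(-k)=\overline{m(k)}$. Then $k\cdot m(p)k$ is non-negative and even in $p$. For any Hermitian $m$ with $m(p)p=0$ we have
\begin{equation}\label{eq:null}
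k\cdot m(p)k=(k-p)\cdot m(p)(k-p),\qquad |k\cdot m(p)k|\le|m(p)|\min\{|k|^2,|k-p|^2\}.
\end{equation}
The \emph{empirical spectrum} is the matrix-valued measure $\mu^\sigma=\sum_ka_k^\sigma(a_k^\sigma)^*\delta_k$.

\subsection{The concept of solutions}
The substitution $z^\sigma(t,x)=\zeta^\sigma(t,x+\sigma B(t)/2)$ turns \eqref{eq:mhd} into
\[
\partial_t\zeta^\sigma+\eps P\big(\zeta^{-\sigma}(\cdot-\sigma B(t))\cdot\nabla\zeta^\sigma\big)=0.
\]
Translations are isometries of all Sobolev spaces, so the classical energy method applies for every continuous path $B$. For smooth data it gives a unique maximal solution, which is smooth in space and adapted. If its lifespan is finite, its $H^5$-norm tends to infinity. The energy $\mathcal E=\|z^+\|_{L^2}^2+\|z^-\|_{L^2}^2$ is conserved along every path.

\subsection{Polynomials}
A \emph{polynomial} of degree $n$ is a sum of monomials
\[
M(k_1,\dots,k_n)[a^{\sigma_1}_{k_1},\dots,a^{\sigma_n}_{k_n}],\qquad k_1+\dots+k_n=0,
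\]
where the \emph{symbol} $M$ is a multilinear form of polynomial growth. Let $N_1\ge N_2\ge N_3$ be the three largest of the $\la k_j\ra$, so that $N_1\le CN_2$. Put $H=\|z^+\|_{H^5}^2+\|z^-\|_{H^5}^2$. Since $\sum_k\la k\ra^3|a_k^\sigma|\le CL^{3/2}H^{1/2}$, a polynomial $F$ of degree $n\ge3$ satisfies
\begin{equation}\label{eq:poly}
|M|\le KN_1^{10}N_3^3\quad\Longrightarrow\quad|F|\le CKL^{3(n-2)/2}H^{n/2}.
\end{equation}

Let $\cN$ be the derivation defined by
\begin{equation}\label{eq:N}
\cN a_k^\sigma=-i\sum_{p+l=k}(a_p^{-\sigma}\cdot l)P_ka_l^\sigma .
\end{equation}
The \emph{momentum} of a monomial is $q=\sum_{\sigma_j=+}k_j$. The monomial in $z$ equals $e^{iq\cdot B}$ times the same monomial in $\zeta$. Hence It\^o's formula gives
\begin{equation}\label{eq:ito}
\mathrm dF=(\eps\cN F+\cL F)\dd t+\sqrt{2\kappa}\,\cD F\cdot\mathrm dW,
\end{equation}
where $\cL$ multiplies a monomial by $iq_1-\kappa|q|^2$ and $\cD$ multiplies it by $iq$.

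Let $\cA F$ be the part of $F$ with $q=0$. Let $\cR$ delete this part and multiply every other monomial by $(\kappa|q|^2-iq_1)^{-1}$, so that $\cL\cR F=\cA F-F$. The operations $\cN$, $\cR$ and $\cD\cR$ multiply the bound of a symbol by at most $CN_1$, $L^2/\kappa$ and $L/\kappa$, respectively.

\section{The kinetic limit}
In this section $\kappa\in(0,1]$ and $T>0$ are fixed, and constants may depend on them. We drop the index $\kappa$ and note that $|\nu^\sigma(p)|\le C|p|^{-2}\le C\omega(p)$.

\subsection{Preparations}
Besides $H$ we use the polynomials
\[
Y=\sum_\sigma\|z^\sigma\|_{L^4}^4,\qquad S=\sum_{\sigma,k}\omega(k)^2|a_k^\sigma|^4,\qquad N_\varphi^\sigma=\sum_k(a_k^\sigma)^*\varphi(k)a_k^\sigma,
\]
where $\varphi$ is bounded and Hermitian. Each is a sum of polynomials that depend on one family only.

Let $F$ depend on $z^\sigma$ only, and write $a=a^\sigma$, $y=a^{-\sigma}$. Then $\cN F=\sum_pV_pF$, where $V_p$ is the derivation with $V_pa_k=-i(y_p\cdot k)P_ka_{k-p}$ and $V_py=0$. The term $V_pF$ has momentum $-\sigma p\ne0$, so $\cA\cN F=0$. We define
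\[
F_1=\cR\cN F=\sum_p\nu^\sigma(p)V_pF,\qquad F_2=\cR\cN F_1,\qquad \cG F=\cA\cN F_1 .
\]
When $\cN$ acts on the factor $y_p$ in $F_1$, the resulting monomials again contain exactly one factor $y$, so their momentum is non-zero. Therefore
\begin{equation}\label{eq:G}
\cG F=\sum_p\nu^\sigma(p)V_{-p}V_pF.
\end{equation}
We have $V_pa_k^*=i(y_p\cdot k)a_{k+p}^*P_k$ and $y_p\cdot p=0$. This gives
\begin{multline*}
V_{-p}V_p(a_ka_k^*)=|y_p\cdot k|^2\big\{P_ka_{k-p}a_{k-p}^*P_k+P_ka_{k+p}a_{k+p}^*P_k\\
-P_kP_{k-p}a_ka_k^*-a_ka_k^*P_{k+p}P_k\big\}.
\end{multline*}
Replacing $p$ by $-p$ in the second and fourth terms, we obtain
\begin{equation}\label{eq:closure}
\cG(a_ka_k^*)=\sum_p|y_p\cdot k|^2\big\{2r(p)P_ka_{k-p}a_{k-p}^*P_k-\nu^\sigma(p)\Pi a_ka_k^*-\overline{\nu^\sigma(p)}\,a_ka_k^*\Pi\big\}.
\end{equation}
This is exactly the right-hand side of \eqref{eq:wke}, evaluated on the empirical spectra.

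\begin{lemma}\label{lem:noloss}
For $F=\|z^\sigma\|_{H^5}^2$, the polynomials $F_1$, $\cN F_1$, $F_2$ and $\cN F_2$ have symbols bounded by $CL^4N_1^{10}N_3^3$.
\end{lemma}

\begin{proof}
Each term arises from $\la k\ra^{10}a_k\cdot a_{-k}$ by at most three substitutions \eqref{eq:N}. Every substitution, except possibly the last, is followed by $\cR$, and $\cR$ occurs at most twice. All intermediate frequencies are sums of final ones. So each term is bounded by $CL^4N_1^{13}$, which suffices if $N_3\ge\eta N_1$ for a small constant $\eta$.

Otherwise exactly two final factors have high frequency. If both descend from the same factor of $F$, then $|k|\le CN_3$ and the term is bounded by $CL^4N_3^{10}N_1^3\le CL^4N_1^{10}N_3^3$. In the remaining case there are exactly two high factors at every stage.

A substitution costs the factor $|l|$ in \eqref{eq:N}. This is at most $CN_3$ if it is applied to a low factor. The same holds if it is applied to a high factor and the high frequency passes to $a_p^{-\sigma}$; we call this a \emph{switch}. If the high frequency passes to $a_l^\sigma$, the cost is at most $CN_1$; we call this a \emph{shift}.

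Consider first terms without a switch. We add up those that differ only in the high factor to which each shift is applied. They carry the same multipliers from $\cR$, because $q$ is determined by the frequencies of the family $-\sigma$, all of which are low. The operators $A_v=P(v\cdot\nabla)P$ are skew for solenoidal $v$. Hence the sum is a matrix element of an iterated commutator
\[
[A_{v_j},\dots,[A_{v_1},\la D\ra^{10}P]\dots],
\]
where $j$ is the number of shifts and the $v_i$ are single solenoidal modes of low frequency.

We bound this commutator by induction. Let $v=\alpha e^{ip\cdot x}$ and $|p|,|p'|\le CN_3$. Suppose that $\mathsf T$ maps the mode $k$ to the mode $k+p'$ by a matrix $\mathsf T(k)=P_{k+p'}\mathsf T(k)P_k$, with $|\partial^\beta\mathsf T(k)|\le C_\beta K|k|^{10-|\beta|}$ for $|k|\ge CN_3$. Then $[A_v,\mathsf T]$ has the matrix
\[
i(\alpha\cdot p')P_{k+p'+p}\mathsf T(k)+i(\alpha\cdot k)\big\{(P_{k+p'+p}-P_{k+p'})\mathsf T(k)+(\mathsf T(k)-\mathsf T(k+p))P_k\big\}.
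\]
By the mean value theorem it obeys the same bounds with $K|\alpha|N_3$ in place of $K$. Thus, after summation, each shift costs only $CN_3$.

Finally consider terms with a switch. Directly after the first switch the two high factors belong to different families, so $|q|\ge cN_1$. If $\cR$ follows, it gains $N_1^{-2}$, which pays for the at most two shifts. If not, this switch is the last substitution. We then apply the previous case to the polynomial before it, and the switch costs $CN_3$.
\end{proof}

From now on $\eps\le L^{-20}$, and $F(t)$ denotes the value of $F$ on the solution at time $t\eps^{-2}$. Stopping times refer to this time scale.

\begin{lemma}\label{lem:av}
Let $\tau\le T$ be a stopping time such that $H\le R$ on $[0,\tau]$. For each $F\in\{H,Y,S,N^\sigma_\varphi\}$ there is a bounded martingale $M_F$, starting at zero, such that
\begin{equation}\label{eq:av}
\Big|F(t)-F(0)-\int_0^t\cG F\dd s-M_F(t)\Big|\le C_RL^{-4}\qquad(t\le\tau).
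\end{equation}
For $F=N_\varphi^\sigma$ we also have
\begin{equation}\label{eq:qv}
\E M_F(\tau)^2\le4\,\E\int_0^\tau\sum_pr(p)|V_pF|^2\dd s+C_RL^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ito} and $\cL F=0$, the polynomial $F^\eps=F+\eps F_1+\eps^2F_2$ satisfies
\[
F^\eps(t)=F^\eps(0)+\int_0^t(\cG F+\eps\cN F_2)\dd s+M_F(t).
\]
Here $M_F$ is a local martingale with quadratic variation $2\kappa\int_0^t|\cD F_1+\eps\cD F_2|^2\dd s$.

By \eqref{eq:poly}, the polynomials $F_1$, $\cG F$, $F_2$ and $\cN F_2$ are bounded by $C_RL^{16}$. For $H$ this uses Lemma \ref{lem:noloss}. For the others the crude bounds on $\cN$ and $\cR$ suffice. The worst case is $\cN S_2$, which has degree $7$ and a symbol bounded by $CL^8N_1^3$. This proves \eqref{eq:av} and shows that $M_F$, stopped at $\tau$, is bounded.

Let $F=N^\sigma_\varphi$ and $\Psi=2\kappa|\cD F_1|^2$. Then $\cD F_2$, $\cR\Psi$ and $\cN\cR\Psi$ are also bounded by $C_RL^{16}$. Applying \eqref{eq:ito} to $\cR\Psi$ gives
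\[
\E\int_0^\tau(\Psi-\cA\Psi)\dd s=\eps^2\,\E\big[\cR\Psi(0)-\cR\Psi(\tau)\big]+\eps\,\E\int_0^\tau\cN\cR\Psi\dd s.
\]
Since $\kappa|p|^2|\nu^\sigma(p)|^2=r(p)$, we have $\cA\Psi=2\sum_pr(p)|V_pF|^2$, and \eqref{eq:qv} follows.
\end{proof}

\subsection{Convergence of the spectrum}
Let $\mathcal S_T$ be the class of pairs of time-dependent spectra that lie in $L^\infty(0,T;L^1((|k|^{-2}+|k|^2)\dd k))$.

\begin{theorem}\label{thm:1}
Let $\kappa\in(0,1]$ and $T>0$. For each $L$ let $0<\eps\le L^{-20}$, and let smooth deterministic initial data be given such that
\begin{equation}\label{eq:data}
\sup_L\,(H+Y+L^3S)(0)<\infty,\qquad \mu^\sigma(0)\to n_{\rm in}^\sigma\dd k\quad\text{weakly}.
\end{equation}
Then \eqref{eq:wke} has a unique solution $n_\kappa\in\mathcal S_T$ with datum $n_{\rm in}$. As $L\to\infty$, the probability that the solution of \eqref{eq:mhd} exists on $[0,T\eps^{-2}]$ tends to one. Moreover, for every bounded continuous Hermitian $\varphi$,
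\begin{equation}\label{eq:conv}
\sup_{t\le T}\Big|N^\sigma_\varphi(t)-\int_{\R^3}\tr\big(\varphi(k)n_\kappa^\sigma(t,k)\big)\dd k\Big|\to0\quad\text{in probability}.
\end{equation}
\end{theorem}

\begin{remark}
Let $n_{\rm in}^\pm$ be Schwartz spectra; they necessarily vanish at the origin. Put $a_k^\sigma=L^{-3/2}n_{\rm in}^\sigma(k)^{1/2}g_k^\sigma$, with standard complex Gaussian vectors $g^\sigma_k$ that are independent of $W$ and, apart from $g^\sigma_{-k}=\overline{g^\sigma_k}$, of each other. Then $\E(H+Y+L^3S)$ is bounded and $\mu^\sigma$ converges in probability. By conditioning on the data, the theorem covers this usual setting of wave turbulence.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\tau_R$ be the first time at which $H+Y+L^3S\ge R$. The theorem is a consequence of three statements, which we prove afterwards.
\begin{itemize}
\item[I.] $\lim_{R\to\infty}\limsup_{L\to\infty}\mathbb P(\tau_R\le T)=0$.
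\item[II.] For all $R$ and all $\varphi\in C_c^\infty(\R^3\setminus\{0\})$,
\begin{equation}\label{eq:res}
\sup_{t\le\tau_R\wedge T}\Big|N_\varphi^\sigma(t)-N_\varphi^\sigma(0)-\int_0^t\cG N_\varphi^\sigma\dd s\Big|\to0\quad\text{in probability}.
\end{equation}
\item[III.] Solutions of \eqref{eq:wke} in $\mathcal S_T$ are unique.
\end{itemize}
The claim on the lifespan follows from I. Fix a countable set $\Phi$ of test functions as in II that is dense in $C_0(\R^3\setminus\{0\})$. Consider, along a subsequence, sample paths with $\tau_R>T$ for which the expression in \eqref{eq:res} tends to zero for every $\varphi\in\Phi$.

On these paths the Cauchy--Schwarz inequality gives, for $\psi\in C_c(\R^3\setminus\{0\})$,
\begin{equation}\label{eq:ui}
\sum_{|k|\le\delta}\omega(k)|a_k^\sigma|^2\le C\delta^{3/2}R^{1/2},\qquad
\sum_k|\psi(k)||a_k^\sigma|^2\le R^{1/2}\Big(L^{-3}\sum_k|\psi(k)|^2\Big)^{1/2}.
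\end{equation}
Together with $H\le R$, this shows that the measures $\mu^\sigma(t)$ are tight and that their limit points are absolutely continuous.

By \eqref{eq:closure}, $\cG N_\varphi^\sigma$ is the integral of a fixed kernel against $\mu^\sigma(\mathrm dk)\otimes\mu^{-\sigma}(\mathrm dp)$. The kernel is bounded by $C\omega(p)\la k\ra^2$ and is continuous outside the Lebesgue null set $\{p=0\}\cup\{k=0\}\cup\{k=p\}$. In particular, $\cG N^\sigma_\varphi$ is uniformly bounded.

By the Arzel\`a--Ascoli theorem, a further subsequence of $\mu^\sigma(t)$ converges weakly, uniformly in $t$, to $n^\sigma(t)\dd k$ with $n\in\mathcal S_T$. The kernel is uniformly integrable, by \eqref{eq:ui} and $H\le R$. We may therefore pass to the limit in $\cG N_\varphi^\sigma$, and $n$ solves \eqref{eq:wke} weakly. By \eqref{eq:null}, for Hermitian $m$ with $m(p)p=0$,
\begin{equation}\label{eq:L1}
\|\omega\,\cK^\sigma[m]u\|_{L^1}\le C\|\omega m\|_{L^1}\|\la k\ra^2u\|_{L^1}.
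\end{equation}
So the equation holds in $L^1(\omega\dd k)$.

Such paths exist by I and II, which proves the existence of $n_\kappa$. If \eqref{eq:conv} failed, I and II would allow us to choose such paths on which the expression in \eqref{eq:conv} stays bounded away from zero. This contradicts III.

\smallskip
\textbf{Ad I.} We first show that
\begin{equation}\label{eq:lyap}
\cG H\le C\mathcal EH,\qquad\cG Y\le C\mathcal EY,\qquad\cG S\le CHS.
\end{equation}

\emph{The functional $H$.} With $w(k)=\la k\ra^{10}$, formula \eqref{eq:closure} gives
\[
\cG\|z^\sigma\|_{H^5}^2=2\sum_{k,p}r(p)|y_p\cdot k|^2|P_{k-p}a_k|^2\big(w(k-p)-w(k)\big).
\]
For $|p|\le|k|/2$ we add the terms $p$ and $-p$. The first-order contributions cancel, and
\[
\Big|\sum_\pm|P_{k\pm p}a_k|^2\big(w(k\pm p)-w(k)\big)\Big|\le C|p|^2|k|^{-2}w(k)|a_k|^2.
\]
For $|p|>|k|/2$ we use $r(p)|k|^2\le C$ and $w(k-p)\le Cw(p)$. Each summand is thus at most $C(w(k)+w(p))|y_p|^2|a_k|^2$, which gives the first bound.

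\emph{The functional $Y$.} Let $z=z^\sigma$, $F=\|z\|_{L^4}^4$, $v=y_pe^{ip\cdot x}$ and $Z_vu=P^\perp(u\cdot\nabla v)$. Since $\operatorname{div}(v\cdot\nabla z)=\operatorname{div}(z\cdot\nabla v)$, we have $V_pz=-v\cdot\nabla z+Z_vz$. Moreover, $\|Z_v\|_{L^4\to L^4}\le C|p||y_p|$. The transport term integrates to zero, so
\[
V_pF=4\int|z|^2z\cdot Z_vz .
\]
Now apply $V_{-p}$. The terms containing $Z_{\bar v}$ are bounded by $C|p|^2|y_p|^2F$. After an integration by parts, the remaining terms equal
\[
4\int|z|^2z\cdot[\bar v\cdot\nabla,Z_v]z=4\int|z|^2z\cdot[\bar v\cdot\nabla,P^\perp](z\cdot\nabla v),
\]
where we used $\bar y_p\cdot p=0$.

The last commutator is $e^{-ip\cdot x}$ times the Fourier multiplier $i(\bar y_p\cdot k)(P_{k-p}-P_k)$. Split this multiplier with a smooth cut-off at $|k|\approx4|p|$. The outer part satisfies Mikhlin's condition with constant $C|p||y_p|$. The inner part is a smooth multiplier of size $C|p||y_p|$, composed with $P$ and with a modulation of $P$. Both parts are therefore bounded on $L^4$ by $C|p||y_p|$, uniformly in $L$ by transference \cite{Gr}. Hence $|V_{-p}V_pF|\le C|p|^2|y_p|^2F$, and \eqref{eq:G} gives the second bound.

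\emph{The functional $S$.} Let $f_k=|a_k|^2$ and $g_k=2\sum_pr(p)|y_p\cdot k|^2f_{k-p}$. By \eqref{eq:closure} we have $\cG f_k\le g_k$. Also $|V_pf_k|^2\le2|y_p\cdot k|^2f_k(f_{k-p}+f_{k+p})$. Consequently
\[
\cG(f_k^2)=2f_k\,\cG f_k+2\sum_pr(p)|V_pf_k|^2\le6f_kg_k.
\]
By \eqref{eq:null}, $\omega(k)|y_p\cdot k|^2\le|y_p|^2\la k-p\ra^2$. So $\omega g$ is bounded by a constant times the convolution of $\omega|y|^2$ with $\la\cdot\ra^2f$. Young's inequality gives $\|\omega g\|_{\ell^2}\le CS^{1/2}H$, and the third bound follows.

\emph{Conclusion.} Let $\rho$ be the first time at which $H+Y\ge R_1$, capped at $T$. The energy is conserved and bounded uniformly in $L$. By \eqref{eq:av}, \eqref{eq:lyap} and Gronwall's lemma,
\[
\E(H+Y)(\rho)\le C+C_{R_1}L^{-4},
\]
with $C$ independent of $R_1$. Hence $H+Y$ reaches $R_1$ by time $T$ with probability at most $C/R_1+o(1)$. In the same way, $\E L^3S(\tau)\le C_{R_1}$ for every stopping time $\tau\le\rho$. So $L^3S$ reaches $R_2$ by time $\rho$ with probability at most $C_{R_1}/R_2$. Choosing first $R_1$ and then $R_2$ large proves I.

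\smallskip
\textbf{Ad II.} For $F=N_\varphi^\sigma$ we have $V_pF=y_p\cdot J_p$, where
\[
J_p=-i\sum_kk\,\big(a_k^*\varphi(k)P_ka_{k-p}-a_{k+p}^*P_k\varphi(k)a_k\big).
\]
The $J_p$ are Fourier coefficients of a finite sum of products of components of $z^\sigma$ and of $\psi(D)z^\sigma$, with $\psi\in C_c^\infty$. Parseval's identity and H\"older's inequality give $\sum_p|J_p|^2\le CY$. Up to time $\tau_R$ we obtain
\[
\sum_pr(p)|V_pF|^2\le C\sup_p\big(\omega(p)|y_p|^2\big)\,Y\le CS^{1/2}Y\le C_RL^{-3/2}.
\]
Now II follows from \eqref{eq:av}, \eqref{eq:qv} and Doob's inequality.

\smallskip
\textbf{Ad III.} Let $n,\tilde n\in\mathcal S_T$ have the same datum. The difference $u=n^\sigma-\tilde n^\sigma$ solves
\[
\partial_tu=\cK^\sigma[m]u+\cK^\sigma[n^{-\sigma}-\tilde n^{-\sigma}]\tilde n^\sigma,\qquad m=n^{-\sigma}.
\]
Write $u^{\rm abs}=(u^2)^{1/2}$. The trace norm is convex with subgradient $\operatorname{sgn}u$, so $\partial_t\tr u^{\rm abs}=\tr(\operatorname{sgn}u\,\partial_tu)$ almost everywhere. Furthermore,
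\[
\tr\big(\operatorname{sgn}u\,\cK^\sigma[m]u\big)\le\tr G[m]u^{\rm abs}-\tr\big((\Gamma+\Gamma^*)u^{\rm abs}\big).
\]
The right-hand side has integral zero, by the change of variables $(k,p)\mapsto(k-p,-p)$. Against the weight $|k|^{-2}$ we drop the second term. By \eqref{eq:null}, the first term then contributes at most $C\|\omega m\|_{L^1}\|u\|_{L^1}$. The source term is controlled by \eqref{eq:L1}. Gronwall's lemma for $\sum_\sigma\|\omega(n^\sigma-\tilde n^\sigma)\|_{L^1}$ now gives $n=\tilde n$.
\end{proof}

\section{Vanishing noise}
In this section $\kappa\in[0,1]$, and constants do not depend on $\kappa$. We use the norms $\|f\|_b=\sup_k\la k\ra^b|f(k)|$, with the operator norm for matrices. Let $X_a$ be the set of pairs of Lipschitz spectra with $\|n\|_a+\|\nabla n\|_{a-1}<\infty$. A solution \emph{in $X_a$} is a continuous function of $(t,k)$ that is bounded in $X_a$ and solves \eqref{eq:wke} pointwise in $k$.

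\subsection{Preparations}
\begin{lemma}\label{lem:ker}
For $l\in\R^3$, $\delta\in(0,1]$ and Lipschitz $f$ we have
\begin{gather}
\int r_\kappa(p)\la p-l\ra^{-4}\dd p\le C,\label{eq:k1}\\
\Big|\int\nu^\sigma_\kappa f\dd p\Big|\le C\big(\|f\|_4\log(e/\delta)+\delta\|\nabla f\|_4\big),\label{eq:k2}\\
\Big|\int(\nu^\sigma_\kappa-\nu^\sigma_0)f\dd p\Big|\le C\sqrt\kappa\,\big(\|f\|_4+\|\nabla f\|_4\big).\label{eq:k3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\gamma=\kappa(p_2^2+p_3^2)$. Then $|\nu_\kappa^\sigma-(\gamma+i\sigma p_1)^{-1}|\le\kappa$, so we may replace $\nu^\sigma_\kappa$ by $(\gamma+i\sigma p_1)^{-1}$. The real part of this kernel has integral $\pi$ in $p_1$, which gives \eqref{eq:k1}.

For $h(s)=f(s,p_2,p_3)$, the imaginary part contributes, up to a sign,
\[
\int_0^\infty\frac{s\,(h(s)-h(-s))}{\gamma^2+s^2}\dd s.
\]
Splitting this integral at $\delta$ and $1$, and then integrating in $(p_2,p_3)$, gives \eqref{eq:k2}. Both the real and the imaginary contribution differ from their limits as $\gamma\to0$ by at most $C\sqrt\gamma\,\|h\|_{C^{1/2}}$. This gives \eqref{eq:k3}.
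\end{proof}

We record three consequences. First, by \eqref{eq:k1},
\begin{equation}\label{eq:cv}
\int r_\kappa(p)\la p\ra^{-b}\la k-p\ra^{-b}\dd p\le C_b\la k\ra^{-b}\qquad(b\ge4).
\end{equation}
Next, let $m$ be Hermitian with $m(p)p=0$. By \eqref{eq:null}, $\Gamma[m](k)=P_k\Gamma_0(k)P_k$, where
\[
\Gamma_0(k)=\int\nu_\kappa^\sigma(p)\,(l\cdot m(p)l)P_l\dd p,\qquad l=k-p.
\]
The functions $l\mapsto l_il_jP_l$ have bounded second derivatives, and $\Gamma_0(0)=0$. Applying \eqref{eq:k2} to $\nabla\Gamma_0$ and using $|\nabla P_k|\le C/|k|$, we get
\begin{equation}\label{eq:Gam}
\la k\ra^{-2}|\Gamma[m](k)|+\la k\ra^{-1}|\nabla\Gamma[m](k)|\le C\big(\|m\|_5\log(e/\delta)+\delta\|\nabla m\|_5\big).
\end{equation}
Finally, \eqref{eq:null}, \eqref{eq:cv} and \eqref{eq:Gam} imply, for $b\ge5$,
\begin{equation}\label{eq:src}
\|\cK_\kappa^\sigma[m]u\|_b\le C_b\big(\|m\|_b\log(e/\delta)+\delta\|\nabla m\|_5\big)\|u\|_{b+2}.
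\end{equation}

\begin{lemma}\label{lem:lin}
Let $8\le b\le a$. Let $m(t)$ be a spectrum, continuous in $(t,p)$, with $\|m\|_a+\|\nabla m\|_{a-1}$ bounded. Let $u_0$ and $g(t)$ be Hermitian Borel functions that are bounded in $\|\cdot\|_b$. Then $\partial_tu=\cK^\sigma_\kappa[m]u+g$, $u(0)=u_0$, has a unique solution with $\|u\|_b$ bounded, and
\[
\|u(t)\|_b\le A(t):=\exp\Big(C\int_0^t\|m\|_a\dd s\Big)\Big(\|u_0\|_b+\int_0^t\|g\|_b\dd s\Big).
\]
If $g=0$ and $u_0$ is a spectrum, then so is $u(t)$.
\end{lemma}

\begin{proof}
Let $w=\la k\ra^{-b}$, where for the moment $6\le b\le a$. We claim that
\[
\cK_\kappa^\sigma[m](wI)=2\int r_\kappa(p)(k\cdot m(p)k)\big(w(k-p)-w(k)\big)\Pi\dd p\le C\|m\|_a\,wI.
\]
On $|p|\le|k|/2$ we symmetrise in $p$, as in the estimate for $H$, and obtain the bound $Cw(k)\int r_\kappa|p|^2|m(p)|\dd p$. On $|p|>|k|/2$ we drop the negative term and use \eqref{eq:null} to obtain $C\|m\|_a\la k\ra^{-a}\int r_\kappa\la k-p\ra^{2-b}\dd p$. Now \eqref{eq:k1} proves the claim. Hence $AwI$ is a supersolution.

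Let $U(t,s,k)$ be the propagator of $-\Gamma[m](k)$, and define
\[
\cT u(t)=\int_0^tU(t,s)\,G[m(s)]u(s)\,U(t,s)^*\dd s .
\]
The map $\cT$ preserves the order of Hermitian matrices. The equation reads $u=f+\cT u$, where $f=Uu_0U^*+\int_0^tUgU^*\dd s$. Let $\bar f$ be the same expression with $u_0$ and $g$ replaced by $\|u_0\|_bwI$ and $\|g\|_bwI$.

Then $\pm f\le\bar f$ and $\bar f+\cT(AwI)\le AwI$. Hence $\sum_j\cT^j\bar f\le AwI$, and $u=\sum_j\cT^jf$ converges pointwise to a solution with the stated bound. If $g=0$ and $u_0$ is a spectrum, every term of the series is a spectrum.

For uniqueness, let $u=\cT u$ with $\|u\|_b$ bounded and $b\ge8$. By \eqref{eq:cv}, $\|G[m]u\|_{b-2}$ is bounded. So $\pm u\le\bar f$ for some $\bar f$ as above, with weight $b-2\ge6$. It follows that $\pm u\le\cT^j\bar f\to0$.
\end{proof}

\subsection{The resonant kinetic equation}

\begin{theorem}\label{thm:2}
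Let $n_{\rm in}\in X_{20}$.
\begin{itemize}
\item[(a)] For some $T>0$, equation \eqref{eq:wke} with $\kappa=0$ has a solution in $X_{20}$ on $[0,T]$.
\item[(b)] Let $n$ be such a solution on an arbitrary interval $[0,T]$. There are $C,\theta>0$, depending on $n$ and $T$, such that $\sup_{t\le T}\|n_\kappa(t)-n(t)\|_{10}\le C\kappa^\theta$ for small $\kappa>0$. In particular, $n$ is unique.
\item[(c)] Let $n$ and $T$ be as in {\rm(b)}, and let the data satisfy \eqref{eq:data}. There is a sequence $\kappa_L\to0$ with the following property. For $\kappa=\kappa_L$ and any $\eps\le L^{-20}$, the solution of \eqref{eq:mhd} exists on $[0,T\eps^{-2}]$ with probability tending to one, and \eqref{eq:conv} holds with $n$ in place of $n_\kappa$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Ad (a).} We treat $a\in\{10,20\}$, any datum $n_{\rm in}\in X_a$ and all $\kappa\in[0,1]$ at once. For a time-dependent pair $m$ in $X_a$, let $u^\sigma$ solve $\partial_tu^\sigma=\cK_\kappa^\sigma[m^{-\sigma}]u^\sigma$ with datum $n_{\rm in}^\sigma$. Suppose that $\|m\|_a,\|u\|_a\le M$ on $[0,T]$.

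For $|h|\le1$, the quotient $(u(\cdot+h)-u)/|h|$ solves the same linear equation with a source $g$, which comes from the $k$-dependence of the coefficients. By \eqref{eq:null}, the coefficient in $G$ has $k$-gradient at most $C|k||m(p)|$. Using \eqref{eq:cv}, and \eqref{eq:Gam} with $\delta=(1+\|\nabla m\|_{a-1})^{-1}$, we find
\[
\|g\|_{a-1}\le C_M\log(e+\|\nabla m\|_{a-1}).
\]
Lemma \ref{lem:lin} therefore yields
\begin{equation}\label{eq:lip}
\sup_t\|\nabla u\|_{a-1}\le C_{M,T}\Big(\|\nabla n_{\rm in}\|_{a-1}+\log\big(e+\sup_t\|\nabla m\|_{a-1}\big)\Big).
\end{equation}

Let $M=2\|n_{\rm in}\|_a$ and $T=c/M$, with $c$ small. Consider the set of $m$ that satisfy $\|m\|_a\le M$ and $\|\nabla m\|_{a-1}\le\lambda$, and are $\lambda'$-Lipschitz in time with respect to $\|\cdot\|_{a-2}$. By Lemma \ref{lem:lin}, \eqref{eq:lip} and \eqref{eq:src}, the map $m\mapsto u$ leaves this set invariant if we choose first $\lambda$ and then $\lambda'$ large. The set is convex, and compact in the norm $\sup_t\|\cdot\|_{a-2}$. The map is continuous in this norm, by Lemma \ref{lem:lin} and \eqref{eq:src} with $b=a-2$. Schauder's theorem gives a solution in $X_a$ on $[0,c/M]$, with $\|n\|_a\le M$. This proves (a).

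For $\kappa>0$, a solution in $X_{10}$ belongs to $\mathcal S_T$ and therefore coincides with $n_\kappa$.

\smallskip
\textbf{Ad (b).} Let $M=2(1+\sup_t\|n\|_{10})$. Suppose that $n_\kappa$ is a solution in $X_{10}$ on $[0,t_0]\subset[0,T]$, with $\|n_\kappa\|_{10}\le M$. By \eqref{eq:lip} with $m=u$, the norm $\|\nabla n_\kappa\|_9$ is bounded independently of $\kappa$ and $t_0$. The difference $u=n_\kappa-n$ solves
\[
\partial_tu^\sigma=\cK_\kappa^\sigma[n_\kappa^{-\sigma}]u^\sigma+\cK_\kappa^\sigma[u^{-\sigma}]n^\sigma+(\cK_\kappa^\sigma-\cK_0^\sigma)[n^{-\sigma}]n^\sigma .
\]
Since $n\in X_{20}$, the integrands in the last term and their $p$-gradients are bounded by $C\la k\ra^{-10}\la p\ra^{-4}$. By \eqref{eq:k3}, the norm $\|\cdot\|_{10}$ of this term is at most $C\sqrt\kappa$.

Put $D(t)=\sqrt\kappa+\sup_{s\le t}\|u(s)\|_{10}$, and estimate the middle term by \eqref{eq:src} with $\delta=\min\{1,D\}$. Lemma \ref{lem:lin} gives, with $C_1=e(2M+1)$,
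\[
D(t)\le C\sqrt\kappa+C\int_0^tD\log(C_1/D)\dd s.
\]
By Osgood's lemma, $D(t_0)\le C\kappa^\theta$, with $C$ and $\theta$ independent of $t_0$. For small $\kappa$ this implies $\|n_\kappa(t_0)\|_{10}\le M/2$. The local result from (a) then extends $n_\kappa$ by the time $c/M$, with $\|n_\kappa\|_{10}\le M$. After finitely many steps we reach $T$.

\smallskip
\textbf{Ad (c).} Fix a metric for weak convergence. For $\kappa=1/j$, Theorem \ref{thm:1} holds for every admissible sequence $\eps$, and hence uniformly in $\eps\le L^{-20}$. So there are $L_1<L_2<\dots$ such that for $L\ge L_j$, with probability at least $1-1/j$, the solution exists on $[0,T\eps^{-2}]$ and its empirical spectra stay within $1/j$ of $n_{1/j}$. Set $\kappa_L=1/j$ for $L_j\le L<L_{j+1}$ and apply (b).
\end{proof}

\subsection{Conclusions}
A vanishing fluctuation of the mean field is enough to justify the closure of \cite{GNNP}, including its principal value terms, on the whole interval where its solution is regular. Our argument gives no rate for $\kappa_L$, and the condition $\eps\le L^{-20}$ has not been optimised. Under this condition the waves cross the box many times. Without noise one then expects the modes with $k_1=0$ to dominate \cite{Na}, so we do not expect Theorem \ref{thm:2}(c) to hold with $\kappa_L=0$. We leave open how fast $\kappa$ may tend to zero, and what happens for larger amplitudes.

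\end{document}
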